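\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\fX}{\mathfrak X}
\newcommand{\tX}{\widetilde X}
\newcommand{\sw}{\overline{\mathfrak{sw}}}
\newcommand{\pmax}{p_{\max}}
\newcommand{\va}{\mathsf a}
\newcommand{\vb}{\mathsf b}
\newcommand{\vc}{\mathsf c}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

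\title[Universality of the maximal geometric genus]{Universality of the maximal geometric genus of plumbed 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{normal surface singularities, geometric genus, plumbing graphs, rational homology spheres, Seiberg--Witten invariant, Gorenstein singularities, universality}
\subjclass[2020]{Primary 32S25, 14J17. Secondary 14B05, 32S50, 57K31, 68Q17}

\begin{abstract}
Let $\cT$ be a negative definite plumbing tree of spheres. The smallest geometric genus of a normal surface singularity with graph $\cT$ is given by a combinatorial formula, and it has been an open problem to determine the largest one. We show that this problem contains the solvability of arbitrary polynomial equations. From any system of equations over $\Z$ we construct, in polynomial time, a tree with two nodes on which the normalized Seiberg--Witten invariant bounds the geometric genus of every analytic structure, and on which this bound is attained if and only if the system has a solution. The extremal singularities are Gorenstein and map onto the set of solutions. It follows that the maximal geometric genus is NP--hard to compute, that it depends on the characteristic, and that attaining it may require any prescribed number field.
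\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A central question about normal surface singularities is how far the link, or equivalently the resolution graph $\cT$, controls the analytic invariants. The main test case is the geometric genus $p_g$. We assume throughout that the link $M(\cT)$ is a rational homology sphere.

The values of $p_g$ on a fixed graph form an interval of integers \cite{Nagy}. Its lower end was found by Nagy and N\'emethi \cite{NaN}: it is $1-\min_{l>0}\chi(l)$, where $\chi$ is the Riemann--Roch function of the lattice of $\cT$. The determination of the upper end $\pmax(\cT)$ has remained open; see the introduction of \cite{Nagy}.

Two candidates have been studied. The first is the normalized Seiberg--Witten invariant $\sw(\cT)$. Extending the Casson Invariant Conjecture \cite{NW}, N\'emethi and Nicolaescu \cite{NN1} conjectured that $p_g\le\sw(\cT)$, with equality for $\Q$--Gorenstein singularities. For graphs with one node one has indeed $\pmax=\sw$ \cite{Pi,NN2,N05}. The identity $p_g=\sw$ also holds for splice quotients \cite{NO08} and for Newton nondegenerate hypersurfaces \cite{Si}, but both parts of the conjecture fail for certain superisolated singularities \cite{LMN}. The surgery formulae of Braun--N\'emethi \cite{BN} and L\'aszl\'o--Nagy--N\'emethi \cite{LNN} come from this circle of ideas: they are topological counterparts of additivity formulae for $p_g$.

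The second candidate is the bound $\mathrm{Path}(\cT)$ given by path lattice cohomology \cite{N08}. It is valid for all analytic structures, and superisolated and Newton nondegenerate singularities attain it \cite{NS}. However, N\'emethi and Okuma \cite{NO17} analysed a graph with $\pmax=3$ and $\mathrm{Path}=4$.

These examples exclude two particular formulae. They leave open the possibility that a finer combinatorial invariant gives the answer.

\subsection{}
We show that the obstruction is of a different nature, and that it appears as soon as the graph has two nodes. To every affine scheme $V$ of finite type over $\Z$ we attach a numerically Gorenstein graph $\cT$ with two nodes such that $\pmax(\cT)\le\sw(\cT)$ and
\[
\pmax(\cT)=\sw(\cT)\quad\Longleftrightarrow\quad V(\C)\neq\emptyset .
\]
Every singularity attaining the bound is Gorenstein and determines a point of $V$, and all points of $V$ arise in this way. The same graph works over every algebraically closed field of characteristic different from $2,3,5$. The precise statement is Theorem \ref{th:main}.

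The graph is constructed in polynomial time. Hence no efficiently computable formula gives $\pmax$ unless $\mathrm{P}=\mathrm{NP}$, and no formula shaped like $\mathrm{Path}$ gives it unless $\mathrm{NP}=\mathrm{coNP}$. Unconditionally, any upper bound which is valid in all characteristics misses the complex value of $\pmax$ by arbitrarily large amounts.

\subsection{}
The mechanism is as follows. One node of $\cT$ carries many legs, attached at points $u_j$ of a rational curve. Contracting the rest of the graph creates a cusp of type $(2,5)$ on this curve. The Jacobian of the cuspidal curve is $\C^2$, with Abel map $u\mapsto(u,u^3)$. The geometric genus reaches $\sw(\cT)$ exactly when certain divisors supported at the $u_j$ have trivial class. We choose the legs so that these conditions express a prescribed system of equations.

The idea of encoding equations in configurations of points goes back to von Staudt and Mn\"ev \cite{Mn}, and Vakil \cite{Va} applied it to moduli spaces. The configurations used here are different, since the exceptional curve has to be a tree of rational curves. The influence of linear systems on rational cuspidal curves on $p_g$ was exploited in \cite{LMN}. We also use Laufer's computation sequences \cite{La}, Pinkham's description of weighted homogeneous singularities \cite{Pi}, and the surgery formula of \cite{BN,LNN}.

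\subsection{}
Section \ref{s:prel} fixes notation and recalls the tools. Section \ref{s:main} states the theorem and derives its consequences. In Section \ref{s:hyper} we translate equations into hypergraphs, and in Section \ref{s:graph} hypergraphs into plumbing graphs. Section \ref{s:upper} treats arbitrary analytic structures on these graphs, and Section \ref{s:model} constructs the extremal ones.

\section{Preliminaries}\label{s:prel}

\subsection{Graphs and singularities}
A \emph{graph} is a connected negative definite plumbing tree with all genera zero. Its lattice $L=L(\cT)$ has basis $\{E_v\}_v$ and intersection form $(\,,\,)$. We write $\delta_v$ for the valency of $v$; a \emph{node} is a vertex with $\delta_v\ge3$. The cycle $Z_K\in L\otimes\Q$ is defined by $(Z_K,E_v)=E_v^2+2$ for all $v$, and $\cT$ is \emph{numerically Gorenstein} if $Z_K\in L$. We put $\chi(l)=-(l,l-Z_K)/2$.

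A cycle $l$ is \emph{anti--nef} on a subgraph if $(l,E_v)\le0$ for all vertices $v$ of that subgraph. If a nonzero cycle is supported on a connected subgraph and is anti--nef on it, then all its coefficients on that subgraph are positive.

Let $\kk$ be an algebraically closed field. A \emph{singularity over $\kk$} is the spectrum $X$ of a complete normal local $\kk$--algebra of dimension two with residue field $\kk$. For $\kk=\C$ these are exactly the completions of normal complex surface germs \cite[Th.~3.8]{A69}. We say that $X$ \emph{has graph} $\cT$ if its minimal good resolution $\tX$ has dual graph $\cT$. Then $p_g(X)=h^1(\cO_{\tX})$, and $\chi(l)=\chi(\cO_l)$ for $l>0$. We denote by $\pmax^{\kk}(\cT)$ the largest geometric genus of such a singularity, and we abbreviate $\cO=\cO_{\tX}$.

The following standard vanishing holds in every characteristic.

\begin{lemma}\label{lem:van}
Let $l>0$, and let $\cL$ be a line bundle with $\deg\cL|_{E_v}\ge-E_v^2-2$ for every $E_v$ in the support of $l$. Then $H^1(\cL|_l)=0$. If the inequality holds for all $v$, then $H^1(\tX,\cL)=0$.
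\end{lemma}

\begin{proof}
Choose $E_v\le l$ with $(l,E_v)<0$. The kernel of $\cL|_l\to\cL|_{l-E_v}$ is a line bundle of degree at least $-1$ on $E_v$. The first claim follows by induction, and the second by the theorem on formal functions.
\end{proof}

\subsection{Computation sequences}\label{ss:steps}
A \emph{step} $l\to l+E_v$ has the \emph{quotient}
\[
\cO(-l)/\cO(-l-E_v)\cong\cO_{\PP^1}(-(l,E_v)).
\]
It is a \emph{Laufer step} if $(l,E_v)>0$, and then the quotient has no sections. It is \emph{neutral} if $(l,E_v)=1$, and then the quotient has no cohomology at all. If $l\le l'$ and $(l',E_v)\le0$, a Laufer step $l\to l+E_v$ satisfies $l+E_v\le l'$.

A \emph{leg of type $\alpha/\omega$} at a vertex $v$ is a component of $\cT\setminus v$ which is a string $F_1,\dots,F_s$, where $F_1$ meets $E_v$, $F_i^2=-b_i\le-2$, and $\alpha/\omega=[b_1,\dots,b_s]$ is the negative continued fraction.

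\begin{lemma}\label{lem:leg}
For $n\ge0$ there is a smallest cycle $m(n)=\sum m_iF_i$ such that $nE_v+m(n)$ is anti--nef on the leg. With $m_0=n$, it is given by $m_i=\ce{m_{i-1}/[b_i,\dots,b_s]}$. In particular $m_1=\ce{n\omega/\alpha}$. One passes from $(n+1)E_v+m(n)$ to $(n+1)E_v+m(n+1)$ by neutral steps.
\end{lemma}

\begin{proof}
The conditions are $m_{i-1}+m_{i+1}\le b_im_i$, where $m_{s+1}=0$. By descending induction they imply $m_i\ge m_{i-1}/[b_i,\dots,b_s]$, and the stated sequence satisfies them. For the last claim add $F_1,F_2,\dots$ in turn, as long as the intersection with the next curve is positive. Each of these intersections equals $1$, and the resulting cycle is anti--nef on the leg.
\end{proof}

\subsection{The Seiberg--Witten invariant}
With the conventions of \cite{LNN}, put
\[
\sw(\cT)=-\mathfrak{sw}_{\sigma_{can}}(M(\cT))-\frac{Z_K^2+\operatorname{rank}L}{8}.
\]
Let $z_w(i)$ be the coefficient of $s^i$ in $(1-s)^{\delta_w-2}$. The coefficient of the topological Poincar\'e series at $l\in L$ is $\prod_wz_w(-(l,E_w))$. Fix a vertex $v$, and let $c_n$ be the sum of these coefficients over all $l\in L$ with $E_v$--coefficient $n$. If a quasipolynomial $q$ satisfies $c_n=q(n)$ for $n\gg0$, then the periodic constant of $\sum c_nt^n$ is $\sum_{n\ge0}(c_n-q(n))$. For the canonical $spin^c$--structure and a single vertex, the surgery formula therefore reads as follows.

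\begin{thm}[{\cite{BN}, \cite[Th.~3.1.1]{LNN}}]\label{th:surg}
If $\{\cT_i\}_i$ are the components of $\cT\setminus v$, then
\[
\sw(\cT)=\sum_i\sw(\cT_i)+\sum_{n\ge0}\big(c_n-q(n)\big).
\]
\end{thm}

The invariant $\sw$ vanishes on strings \cite[\S8.1]{LNN}.

To compute $c_n$, let $w_i$ be the vertex of $\cT_i$ adjacent to $v$. Using the valencies of $\cT$, set
\[
P_{i,n}(s)=\sum_{l\in L(\cT_i)}s^{l_{w_i}}\prod_{w\in\cT_i}z_w\big(-(l+nE_v,E_w)\big).
\]
Directly from the definition,
\begin{equation}\label{eq:cn}
c_n=\text{the coefficient of }s^{-nE_v^2}\text{ in }(1-s)^{\delta_v-2}\prod_iP_{i,n}(s).
\end{equation}
For a leg of type $\alpha/\omega$ and any $n\in\Z$ one has
\begin{equation}\label{eq:Pleg}
P_{i,n}(s)=s^{\ce{n\omega/\alpha}}/(1-s).
\end{equation}
Indeed, $l$ contributes only if $l+nE_v$ is orthogonal to all curves of the leg but the last. Then $l$ is determined by its first coefficient $m$, and the intersection with the last curve is $n\omega-m\alpha$.

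\section{The main result}\label{s:main}

\subsection{}
We call a field \emph{admissible} if it is algebraically closed and its characteristic is not $2$, $3$ or $5$. The \emph{size} of a numerically Gorenstein graph is the sum of the absolute values of all Euler numbers and of all coefficients of $Z_K$. Thus the data of the graph are counted in unary.

\begin{thm}\label{th:main}
Let $V\subset\mathbb A^r_{\Z}$ be given by finitely many polynomials, and let $g\ge1$. There is a numerically Gorenstein graph $\cT$ with exactly two nodes which has the following properties for every admissible field $\kk$.

Singularities over $\kk$ with graph $\cT$ exist. Each such $X$ determines a point $\varrho(X)\in\kk^r$, whose coordinates are sums of cross ratios of intersection points on one exceptional curve. Moreover:
\begin{enumerate}
\item[(a)] $p_g(X)\le\sw(\cT)$, and if equality holds then $X$ is Gorenstein;
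\item[(b)] if $p_g(X)>\sw(\cT)-g$, then $\varrho(X)\in V(\kk)$;
\item[(c)] every point of $V(\kk)$ equals $\varrho(X)$ for some $X$ with $p_g(X)=\sw(\cT)$.
\end{enumerate}
The size of $\cT$, and the time needed to compute $\cT$ and $\sw(\cT)$, are bounded by a polynomial in $g$ and the bit length of the given equations.
\end{thm}

In particular,
\begin{equation}\label{eq:dich}
\pmax^{\kk}(\cT)=\sw(\cT)\ \text{ if }V(\kk)\ne\emptyset,\qquad
\pmax^{\kk}(\cT)\le\sw(\cT)-g\ \text{ if }V(\kk)=\emptyset.
\end{equation}

\subsection{}
We derive three consequences.

\begin{cor}\label{cor:NP}
Consider numerically Gorenstein graphs with two nodes.
\begin{enumerate}
\item[(a)] It is NP--hard to decide whether some complex singularity with graph $\cT$ satisfies $p_g=\sw(\cT)$. For some $\varepsilon>0$ it is NP--hard to compute $\pmax^{\C}(\cT)$ even up to an additive error $\mathrm{size}(\cT)^\varepsilon$.
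\item[(b)] Unless $\mathrm{NP}=\mathrm{coNP}$, there is no formula $\pmax^{\C}(\cT)=\min_\gamma B(\cT,\gamma)$ in which $\gamma$ runs over words of polynomial length and $B$ is computable in polynomial time.
\end{enumerate}
\end{cor}

\begin{proof}
A Boolean formula in $3$--conjunctive normal form is satisfiable if and only if the equations $\xi_i^2=\xi_i$, together with one cubic equation for each clause, have a complex solution. Let $\ell\ge2$ be the length of this system, and take $g=4\ell$. Then $\mathrm{size}(\cT)\le\ell^{1/\varepsilon}$ for an absolute constant $\varepsilon>0$, and (a) follows from \eqref{eq:dich}. Under the hypothesis of (b), a word $\gamma$ with $B(\cT,\gamma)<\sw(\cT)$ would be a certificate of unsatisfiability.
\end{proof}

The bound $\mathrm{Path}(\cT)$ is the minimum, over all sequences of steps from $0$ to $Z_K$, of the sum of the $h^1$ of the quotients. So it has the shape described in (b). It also bounds $p_g$ in every characteristic, hence the next statement applies to it.

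\begin{cor}\label{cor:char}
For every prime $p\ge7$ and every $g\ge1$ there are graphs $\cT$ and $\cT'$ with two nodes such that
\[
\pmax^{\overline{\mathbb F}_p}(\cT)\ge\pmax^{\C}(\cT)+g
\qquad\text{and}\qquad
\pmax^{\C}(\cT')\ge\pmax^{\overline{\mathbb F}_p}(\cT')+g .
\]
In particular, any function of the graph which bounds $p_g$ in characteristic $p$ exceeds $\pmax^{\C}$ by arbitrarily large amounts.
\end{cor}

\begin{proof}
Apply \eqref{eq:dich} to the equation $p=0$, and to the equation $p\xi=1$.
\end{proof}

\begin{cor}\label{cor:field}
Let $F$ be a number field. There is a graph $\cT$ with two nodes such that every field of definition of a complex singularity with graph $\cT$ and maximal geometric genus contains a conjugate of $F$. These singularities are Gorenstein. They form at least $[F:\Q]$ classes under deformations of the resolution which preserve the graph and $p_g$.
\end{cor}

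\begin{proof}
Let $V\subset\mathbb A^1$ be defined by the minimal polynomial of an integral generator of $F$. For $\sigma\in\operatorname{Aut}(\C)$ we have $\varrho(X^\sigma)=\sigma(\varrho(X))$, so $\varrho(X)$ lies in every field of definition of $X$. Cross ratios vary continuously in families. On the extremal singularities, $\varrho$ takes exactly the $[F:\Q]$ values in $V(\C)$.
\end{proof}

\begin{remark}
(1) Every numerically Gorenstein graph supports a complex Gorenstein singularity \cite{PP}. If $V(\C)=\emptyset$, then all Gorenstein structures on $\cT$ miss the Seiberg--Witten identity by at least $g$.

(2) The theorem concerns rational homology spheres. We make no claim about the restriction of the problem to integral homology spheres, or to complete intersections.
\end{remark}

\section{From equations to hypergraphs}\label{s:hyper}

\subsection{}
From now on $\kk$ is admissible. For $u\in\kk$ we write $[u]=(u,u^3)\in\kk^2$.

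\begin{lemma}\label{lem:block}
Let $n\ge4$. Every element of $\kk^2$ equals $[u_1]+\dots+[u_n]$ for distinct $u_i$, which can be chosen outside any given finite set.
\end{lemma}

\begin{proof}
Choose $n-4$ points freely, and let $(s_1,s_3)$ be the sum required of the other four. If it is zero, take $\pm u,\pm u'$ with $u,u'$ general. Otherwise $(s_3-u^3)-(s_1-u)^3$ is a nonzero polynomial in $u$. So after choosing one more general point, we need three points with a sum $(s_1,s_3)$ for which $c=(s_3-s_1^3)/3$ is nonzero. By Newton's identities, the roots of $(U-s_1)(U^2+\tau)=c$ have this sum for every $\tau$. They form the fibre over $\tau$ of the separable rational function $c/(U-s_1)-U^2$. For general $\tau$ they are distinct and avoid any given finite set.
\end{proof}

\subsection{}
A \emph{hypergraph} $\cH$ will be a finite set $I$ together with a collection of subsets $e\subset I$ of nine elements, called edges.

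\begin{prop}\label{prop:hyper}
Given $V$ and $g$, one can construct in polynomial time a hypergraph $\cH$ and a map $\varrho$ from injective maps $u:I\to\kk$ to $\kk^r$, with the following properties. Each coordinate of $\varrho$ is a sum of ratios $(u_j-u_o)/(u_{j'}-u_o)$, and for every admissible $\kk$:
\begin{enumerate}
\item[(a)] every point of $V(\kk)$ equals $\varrho(u)$ for an injective $u$ such that $\sum_{j\in e}[u_j]=0$ for all edges $e$;
\item[(b)] if $u$ is injective, $\kappa\in\{2,3\}$, and $\sum_{j\in e}(u_j,u_j^\kappa)$ has the same value on all edges with fewer than $2g$ exceptions, then $\varrho(u)\in V(\kk)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: bilinear equations.}
Introduce a new variable for each intermediate result in the evaluation of the equations, building integers by doubling and powers by squaring. The new variables are polynomials in the old ones, so we may discard their coordinates at the end. Hence we may assume that the equations are $\sum_{i,i'=0}^rc_{ii'}\xi_i\xi_{i'}=0$, where $\xi_0=1$ and $|c_{ii'}|\le2$.

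Let $\Lambda=\{0\}\cup(\{1,\dots,r\}\times\{1,2,3\})$, and take variables $\va_\lambda,\vb_\lambda$ $(\lambda\in\Lambda)$ and $\vc$. Put $\bar\va_0=\va_0$ and $\bar\va_i=\va_{i1}+\va_{i2}+\va_{i3}$, and define $\bar\vb_i$ in the same way. Consider the bilinear forms $\beta=\sum\beta_{\lambda\mu}\va_\lambda\vb_\mu$ given by
\begin{equation}\label{eq:bil}
\bar\va_i\bar\vb_0-\bar\va_0\bar\vb_i\quad(1\le i\le r),\qquad
\sum c_{ii'}\bar\va_i\bar\vb_{i'}\quad(\text{one for each equation}).
\end{equation}
When $\va_0\vb_0\ne0$, they all vanish if and only if $(\bar\va_i/\va_0)_i$ and $(\bar\vb_i/\vb_0)_i$ are the same point of $V$.

\emph{Step 2: relations in $\kk^2$.}
Let $\mathcal F$ be the set of linear forms
\[
\va_\lambda,\quad\vb_\mu,\quad\vc,\quad\va_\lambda+\vb_\mu,\quad\va_\lambda+\vc,\quad\vb_\mu+\vc,\quad\va_\lambda+\vb_\mu+\vc\qquad(\lambda,\mu\in\Lambda).
\]
Let $I_0$ consist of two symbols $o,o'$ and of three symbols $F,F',F''$ for each $F\in\mathcal F$. For an injective map $u:I_0\to\kk$ write $[j]$ for $[u_j]$, and put $\ell(F)=8[F]-[F']-7[o]$. We impose the following relations.
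\begin{enumerate}
\item[(R1)] $[\vc]+[o']=2[o]$.
\item[(R2)] $4[F']+[F'']=5[F]$ for all $F\in\mathcal F$.
\item[(R3)] $\ell(F)=\sum_G\ell(G)$ for all $F\in\mathcal F$, where $G$ runs over the variables occurring in $F$.
\item[(R4)] For each form $\beta$ in \eqref{eq:bil},
\[
\sum_{\lambda,\mu}\beta_{\lambda\mu}\big([\va_\lambda+\vb_\mu+\vc]-[\va_\lambda+\vb_\mu]-[\va_\lambda+\vc]-[\vb_\mu+\vc]+[\va_\lambda]+[\vb_\mu]+[\vc]-[o]\big)=0.
\]
\end{enumerate}

The first coordinate of (R1) gives $u_\vc=u_o+d$ and $u_{o'}=u_o-d$, with $d\neq0$. The second then reads $6u_od^2=0$. So (R1) says that $u_o=0$ and $u_{o'}=-u_\vc$. Similarly, in (R2) we have $u_{F'}=u_F+d$, $u_{F''}=u_F-4d$ and $60d^2(u_F-d)=0$. So (R2) says that $u_{F'}=2u_F$ and $u_{F''}=-3u_F$.

Given these, $\ell(F)=(6u_F,0)$, and (R3) says that $u_F$ is the value of $F$ at the point $(u_\va,u_\vb,u_\vc)$. Then (R4) becomes $6u_\vc\,\beta(u_\va,u_\vb)=0$. By injectivity $u_\vc$, $u_{\va_0}$ and $u_{\vb_0}$ are nonzero. Therefore the relations imply that
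\[
\varrho(u):=\Big(\sum_{s=1}^3\frac{u_{\va_{is}}-u_o}{u_{\va_0}-u_o}\Big)_{1\le i\le r}
\]
lies in $V(\kk)$.

Conversely, let $\xi\in V(\kk)$, and consider the vector space defined by $\bar\va_i=\xi_i\va_0$ and $\bar\vb_i=\xi_i\vb_0$ for all $i$. On it, any two of the $\va_\lambda$ are linearly independent, and so are any two of the $\vb_\mu$. Hence any two members of $\mathcal F$ are linearly independent on it. So the linear functions $0$, $-\vc$, $F$, $2F$, $-3F$ $(F\in\mathcal F)$ are pairwise distinct. Their values at a general point form an injective solution $u$ of the relations with $\varrho(u)=\xi$.

\emph{Step 3: edges.}
In each relation the coefficients add up to zero. After cancellation, each nontrivial relation can therefore be written as
\[
\sum_{i\in\Z/s}\big([j_i]-[j_i']\big)=0,\qquad j_i,j_i'\in I_0,\quad j_i\ne j_i'.
\]
For each $i\in\Z/s$ adjoin two new sets $P_i,Q_i$ of four elements, and take the edges
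\[
\{j_i\}\cup P_i\cup Q_i\qquad\text{and}\qquad\{j'_i\}\cup P_{i+1}\cup Q_i .
\]
Do this $2g$ times for each relation, using new sets every time. This defines $\cH$.

For (a), start from the solution of Step 2. Because the relation holds, there are $\pi_i\in\kk^2$, $i\in\Z/s$, with $\pi_{i+1}=\pi_i+[j_i]-[j'_i]$. By Lemma \ref{lem:block} we can choose the points of $P_i$ with sum $\pi_i$ and those of $Q_i$ with sum $-\pi_i-[j_i]$, keeping all points distinct. Then all edges have sum zero.

For (b), each relation has a copy without exceptional edges. Subtracting the two edge sums for each $i$ and adding over $i$, we see that all relations hold with $(u,u^\kappa)$ in place of $[u]$. For $\kappa=2$ the relation (R1) would give $2d^2=0$, contrary to injectivity. So $\kappa=3$, and Step 2 applies.
\end{proof}

\section{The construction of the graph}\label{s:graph}

\subsection{The Seifert invariants}
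We next store the hypergraph in the jumps of a sum of floor functions.

\begin{prop}\label{prop:theta}
From $\cH$ one can construct in polynomial time an odd prime $a$, an interval of integers $W\subset(0,a/2)$, a finite set $J\supset I$, and rational numbers $\theta_j$ $(j\in J)$ with distinct denominators $\alpha_j>1$. All the integers involved are polynomially bounded, and the function
\[
D(n)=\sum_{j\in J}\fl{n\theta_j}
\]
has the following properties.
\begin{enumerate}
\item[(i)] $a\theta_j+1/\alpha_j\in\Z$ and $\fl{n\theta_j}+\fl{(a-n)\theta_j}=\fl{a\theta_j}$ for all $j$ and all $n\in\Z$. Moreover $D(a)=2$.
\item[(ii)] For $0<n<a/2$, one has $D(n)=0$ if $n\in W$ and $D(n)<0$ otherwise.
\item[(iii)] There are a set $B\subset J\setminus I$ and distinct integers $n_e$, indexed by the edges, such that $n_e-1,n_e\in W$ and
\[
\fl{n_e\theta_j}-\fl{(n_e-1)\theta_j}=
\begin{cases}1&j\in e,\\-1&j\in B,\\0&\text{otherwise.}\end{cases}
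\]
\item[(iv)] Every injective $u:I\to\kk$ with $\sum_{j\in e}[u_j]=0$ for all $e$ extends to an injective $u:J\to\kk$ such that $G(n):=\sum_{j\in J}\fl{n\theta_j}[u_j]$ vanishes for all $n\in W\cup\{a\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu=|I|$. Let $p_j$ $(j\in I)$ be the first $\nu$ primes greater than $\nu$, and let $P$ be the largest of them. Put $b=4\nu P^9+9=2q+1$ and $b'=b+2$. Since $(q+1)b-qb'=1$, the open interval
\[
\Phi=\Big(\frac qb,\frac{q+1}{b'}\Big)\subset\Big(\frac13,\frac12\Big)
\]
has length $1/(bb')$ and contains no fraction with denominator at most $b'$. Choose a prime $a$ with $b^3/2<a<b^3$. Let $W=\{n\in\Z:n/a\in\Phi\}$, and let $W'$ be $W$ without its smallest element. Since $a/(bb')>b/4$, we have $|W'|\ge\nu P^9$.

For an integer $C$ prime to $a$, put $f_C(n)=\fl{nC/a}$. Its \emph{jump} at $n$ is $f_C(n)-f_C(n-1)$. We need four facts.

(1) \emph{If $0<|C|\le b'$, then $f_C$ is constant on $W$. For $0<n<a$ one has $f_{-C}(n)=-1-f_C(n)$ for every $C$, and $f_{1-a}(n)=-n$.} This is immediate.

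(2) \emph{For each $n\in W'$ there is $C(n)$ with $0<C(n)<a$ such that $f_{C(n)}$ has jump $1$ at $n$ and jump $0$ elsewhere in $W'$.} The fractions $(b(q+1)-s)/(bb'-2s)$, $0\le s\le b$, run from one end of $\Phi$ to the other, in steps of length at most $1/b^3<1/a$. So one of them lies between $(n-1)/a$ and $n/a$. Let $C(n)=bb'-2s$ be its denominator. As $C(n)\le bb'<a$, the fraction lies strictly between these two numbers, and $\Phi$ contains no other multiple of $1/C(n)$.

(3) \emph{For $j\in I$ let $C_j=\ce{a/p_j}$. On $W'$ the jump of $f_{C_j}$ is $1$ on one residue class modulo $p_j$, and $0$ elsewhere.} Indeed, $\epsilon=C_jp_j-a$ satisfies $0<\epsilon<p_j$. We have $f_{C_j}(n)=\fl{(n+f_\epsilon(n))/p_j}$, and $f_\epsilon$ is constant on $W$.

(4) \emph{The function $f_3+b'f_b+bf_{-b'}$ vanishes on $W$ and is negative at all other $n\in(0,a/2)$.} With $y=n/a$, it equals $\fl{3y}-\big(b\ce{b'y}-b'\fl{by}\big)$. The expression in parentheses is a positive integer. It equals $1$ exactly when $\fl{by}=q$ and $\ce{b'y}=q+1$, that is, when $y\in\Phi$. Finally $\fl{3y}\le1$, with equality on $\Phi$.

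Let $e$ be an edge. The integers which lie in the residue class (3) for every $j\in e$ form a progression with difference $\prod_{j\in e}p_j\le P^9$. The set $W'$ contains $\nu$ consecutive terms of it. For each $j\notin e$, at most one of these lies in the class of $j$, since $p_j>\nu$. So there is $n_e\in W'$ at which $f_{C_j}$ jumps exactly for $j\in e$. Different edges give different $n_e$.

We now build a list $(C_j)_{j\in J}$ in five stages.
\begin{itemize}
\item Take the $C_j$, $j\in I$, and nine copies of $1-a$, indexed by $B$.
\item For each $n\in W'$ different from all $n_e$, add nine copies of $C(n)$, indexed by $B_n$. Add also one copy of $-C(n)$ for each $j\in I$ such that $f_{C_j}$ jumps at $n$. Now $\sum f_C$ is a constant $\sigma$ on $W$.
\item Add $|\sigma|+4$ copies of $3$, indexed by $B'$, and $|\sigma|+4+\sigma$ copies of $-1$. Now $\sum f_C$ vanishes on $W$.
\item Add the entries of (4), namely one $3$, $b'$ copies of $b$ and $b$ copies of $-b'$, so many times that $\sum f_C$ becomes negative on $(0,a/2)\setminus W$.
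\item Add four copies of $2$, indexed by $B''$. Then add further copies of $2$, or of the pair $3,-2$, until $\sum(C-1)=2$. These change $\sum(C-1)$ by $+1$ and $-1$ respectively. They do not change $\sum f_C$ on $W$, and do not increase it on $(0,a/2)$.
\end{itemize}
The entries and the length of the list are polynomially bounded, and every choice can be made by exhaustive search.

Choose distinct integers $\alpha_j$ with $a<\alpha_j<(|J|+1)a$ and $C_j\alpha_j\equiv1\pmod a$, and put
\[
\theta_j=\frac{C_j}{a}-\frac1{a\alpha_j}.
\]
This number has denominator $\alpha_j$. Since $\alpha_j>a$, we have $\fl{n\theta_j}=f_{C_j}(n)$ for $0\le n<a$. This gives (ii) and (iii). The numbers $n\theta_j$ and $(a-n)\theta_j$ lie in $\alpha_j^{-1}\Z$ and add up to $C_j-1/\alpha_j$. So their integral parts add up to $C_j-1$, which gives (i).

For (iv) we use Lemma \ref{lem:block} repeatedly, always avoiding the points already chosen. Choose the points of $B$ with sum zero. Then $G(n_e)=G(n_e-1)$ for all $e$, whatever the other points are. Choose the remaining points outside the sets $B_n,B',B''$ arbitrarily. Choose the points of each $B_n$ so that $G(n)=G(n-1)$. Now $G$ is constant on $W$. In this constant the points of $B'$ have coefficient $1$ and those of $B''$ have coefficient $0$, so we can choose $B'$ to make it vanish. Finally, the points of $B''$ have coefficient $1$ in $G(a)$, and we choose them so that $G(a)=0$.
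\end{proof}

By (i), $a\sum_j\theta_j=2+\sum_j(1-1/\alpha_j)>0$. In particular $D(n)<0$ for $n<0$. Put
\[
M=(a+1)/2,\qquad W_0=W\cup\{0\},\qquad N=|W_0|.
\]
Since $D(n)+D(a-n)=2$, we obtain
\begin{equation}\label{eq:D}
\begin{aligned}
&D(n)\le0\ \text{ for }n<M,&&\text{with equality exactly when }n\in W_0,\\
&D(n)\ge2\ \text{ for }n\ge M,&&\text{with equality exactly when }a-n\in W_0.
\end{aligned}
\end{equation}

\subsection{The Brieskorn subgraph}\label{ss:T1}
Put $\rho=10a+1$, and let $S=\langle2,5\rangle=\{0,2,4,5,6,\dots\}$. Let $\cT_1$ be the graph of the singularity
\[
\eta^2=\xi^5+z^\rho .
\]
It has a node $E_1$ with $E_1^2=-1$ and three legs, of types $[2]$, $[3,2]$ and $\rho/a=[11,2,\dots,2]$. The last is the \emph{long leg}. It has $a$ vertices, and we call its end $E_w$.

We recall the standard description of this singularity (\cite{Pi}; see \cite{Mo} for arbitrary characteristic). Its graded ring is $\bigoplus_{k\ge0}H^0(\cO_{\PP^1}(d(k)))$, where
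\[
d(k)=k-\ce{k/2}-\ce{2k/5}-\ce{ak/\rho},
\]
and $z,\xi,\eta$ have degrees $10,2\rho,5\rho$. Thus
\begin{equation}\label{eq:d}
h^0(\cO_{\PP^1}(d(k)))=\#\{(i,s)\in\Z_{\ge0}\times S:\ 10i+\rho s=k\}.
\end{equation}
The geometric genus is the dimension of the part of this ring of degree at most $3\rho-10$, and equals
\begin{equation}\label{eq:pg1}
\sum_{k\ge0}h^1(\cO_{\PP^1}(d(k)))=4a.
\end{equation}
Theorem \ref{th:surg} at the node, with \eqref{eq:cn} and \eqref{eq:Pleg}, gives $\sw(\cT_1)=4a$ as well.

The divisor of $z$ on the resolution is the sum of a smooth curve transversal to $E_w$ and of a cycle $Z$. This cycle and $Y:=Z_K(\cT_1)$ have the following coefficients.
\[
\begin{array}{c|c|c|c|c}
 & E_1 & [2] & [3,2] & \text{long leg}\\ \hline
Z & 10 & 5 & 4,\ 2 & 1,\ 1,\ \dots,\ 1\\
Y & 30a-6 & 15a-3 & 12a-2,\ 6a-1 & 3a,\ 3a-3,\ \dots,\ 3
\end{array}
\]
One checks that $\chi(Z)=-1$.

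Let $y(k)$ be the sum of $kE_1$ and of the three cycles $m(k)$ of Lemma \ref{lem:leg}. Then $(y(k),E_1)=-d(k)$. The cycles $y(k)$ increase with $k$, and the coefficient of $E_w$ in $y(s\rho)$ is $s$.

\subsection{The graph $\cT$}\label{ss:T}
Add to $\cT_1$ a vertex $E_0$, adjacent to $E_w$, with
\[
E_0^2=-1-\sum_{j\in J}\ce{\theta_j}.
\]
For each $j\in J$ attach to $E_0$ a leg of type $\alpha_j/\omega_j$, where $\omega_j/\alpha_j=\ce{\theta_j}-\theta_j$. This is $\cT$.

The cycle $E_0+Z$ is orthogonal to $L(\cT_1)$. So the projection of $E_0$ orthogonal to all other curves has square $E_0^2+1+\sum\omega_j/\alpha_j=-\sum\theta_j<0$, and $\cT$ is negative definite. Its nodes are $E_0$ and $E_1$, and its only $(-1)$--curve is $E_1$. It has no nontrivial automorphism, because the $\alpha_j$ are distinct.

For $n\ge0$ put
\[
x(n)=n(E_0+Z)+\sum_{j\in J}m_j(n),
\]
where $m_j(n)$ is the cycle of Lemma \ref{lem:leg} on the leg $j$. This is the smallest cycle with $E_0$--coefficient $n$ which is anti--nef on $\cT\setminus E_0$. Its coefficient on the first curve of the leg $j$ is $n\ce{\theta_j}-\fl{n\theta_j}$. Hence
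\begin{equation}\label{eq:x}
(x(n),E_0)=-D(n),\qquad(x(n),E_v)=0\ \text{ for }v\in\cT_1 .
\end{equation}
One passes from $x(n)$ to $x(n+1)$ by adding $Z$, then $E_0$, and then making neutral steps. This gives
\begin{equation}\label{eq:chi}
\chi(x(n+1))-\chi(x(n))=D(n)-1.
\end{equation}

\begin{lemma}\label{lem:ZK}
$Z_K=x(a)+Y+Z+E_0$. In particular $\cT$ is numerically Gorenstein, and its size is polynomially bounded.
\end{lemma}

\begin{proof}
We check the adjunction formulae. On $\cT_1$ they hold by the definition of $Y$. The intersection of the right hand side with $E_0$ is $-2+3+1+E_0^2$, as required.

Consider a leg $F_1,\dots,F_s$ at $E_0$, of type $\alpha/\omega=[b_1,\dots,b_s]$. By Proposition \ref{prop:theta}(i), $\lambda_1=(a\omega-1)/\alpha$ is an integer. Put $\lambda_0=a$ and $\lambda_{i+1}=b_i\lambda_i-\lambda_{i-1}$. Then $\lambda_{s+1}=\alpha\lambda_1-\omega\lambda_0=-1$. So $\lambda=aE_0+\sum_{i=1}^s\lambda_iF_i$ is orthogonal to $F_1,\dots,F_{s-1}$, and $(\lambda,F_s)=1$. With $F=\sum F_i$ we get $(\lambda+F+E_0,F_i)=2-b_i$ for all $i$.

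It remains to show that $\lambda+F=aE_0+m(a)$. The cycle $\lambda+F$ is anti--nef on the leg, so it is at least $aE_0+m(a)$. Conversely, $aE_0+m(a)-\lambda$ is nonzero, supported on the leg and anti--nef on it, so it is at least $F$.
\end{proof}

\begin{lemma}\label{lem:sw}
With $c_n=\#\{s\in S:s\le D(n)\}$,
\[
\sw(\cT)=4a+\sum_{n=0}^{a}\big(c_n-D(n)+1\big)=4a+2N-\chi(x(M)).
\]
\end{lemma}

\begin{proof}
We apply Theorem \ref{th:surg} at $E_0$. To find the series $P_{1,n}$ of the component $\cT_1$, write $l=nZ+l'$. The vertices of the long leg have valency two in $\cT$, so only those $l'$ which are orthogonal to all of them contribute. If such an $l'$ has coefficient $m$ at $E_w$, then its coefficients along the long leg are $m,2m,\dots,am$, and its coefficient at $E_1$ is $\rho m$. By \eqref{eq:Pleg}, summation over the two short legs gives the coefficient of $s^{d(\rho m)}$ in $1/(1-s)$. By \eqref{eq:d} this is $1$ for $m\in S$ and $0$ otherwise. Thus $P_{1,n}(s)=s^n\sum_{m\in S}s^m$.

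Now \eqref{eq:cn} and \eqref{eq:Pleg} show that the coefficients of the reduced series are the stated numbers $c_n$. By \eqref{eq:D}, $c_n=D(n)-1$ for $n>a$, and this is a quasipolynomial. The first equality follows.

For $n<M$, $c_n$ is $1$ on $W_0$ and $0$ elsewhere. For $n\ge M$, $c_n-D(n)+1$ is $1$ if $a-n\in W_0$ and $0$ otherwise. Together with \eqref{eq:chi}, this gives the second equality.
\end{proof}

This proves the assertions of Theorem \ref{th:main} about size and running time.

\section{The proof of Theorem \ref{th:main}(a) and (b)}\label{s:upper}

\subsection{}
Let $X$ be any singularity over $\kk$ with graph $\cT$. Choose an affine coordinate $u$ on $E_0$ which has its pole at $E_0\cap E_w$, and put $t=1/u$. Let $u_j$ be the point where the leg $j$ meets $E_0$. We define
\[
\varrho(X)=\varrho\big((u_j)_{j\in I}\big).
\]
This does not depend on the choice of $u$, and its coordinates are sums of cross ratios.

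\subsection{The upper bound}
By \ref{ss:steps} and the minimality of $x(n+1)$, one can pass from $x(n)+E_0$ to $x(n+1)$ by Laufer steps. Hence restriction to $E_0$ gives an injection
\begin{equation}\label{eq:inj}
H^0\big(\cO(-x(n))/\cO(-x(n+1))\big)\hookrightarrow H^0(\cO_{\PP^1}(D(n))).
\end{equation}
By \eqref{eq:D} it follows that $h^0(\cO_{x(M)})\le N$.

Call $n\in W_0$ \emph{attained} if some $\varphi_n\in H^0(\cO(-x(n)))$ has order exactly $n$ along $E_0$. Let $N'$ be the number of attained elements. By \eqref{eq:inj}, $N'=\dim H^0(\cO)/H^0(\cO(-x(M)))$. The exact sequence $0\to\cO(-x(M))\to\cO\to\cO_{x(M)}\to0$ therefore gives
\begin{equation}\label{eq:RR}
p_g(X)=N'-\chi(x(M))+h^1(\cO(-x(M))).
\end{equation}

\begin{lemma}\label{lem:tail}
One has
\[
h^1(\cO(-x(M)))\le4a+N\qquad\text{and}\qquad h^1\big(\cO(-x(M))/\cO(-Z_K+E_0)\big)\le4a+N-1.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:van}, $H^1(\cO(-Z_K))=0$. So for the first inequality it suffices to bound $h^1$ of $\cO(-x(M))/\cO(-Z_K)$. We filter this sheaf by going from $x(M)$ to $x(M)+Y$, and from there to $Z_K$.

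The first piece is $\cL|_Y$, where $\cL=\cO(-x(M))$ has degree zero on all curves of $\cT_1$. It is a quotient of $\cL|_{y(k)}$ for large $k$. By Lemma \ref{lem:leg}, the latter is filtered by the sheaves $\cO_{\PP^1}(d(i))$, $i<k$, and by sheaves without cohomology. So $h^1(\cL|_Y)\le4a$, by \eqref{eq:pg1}.

Next, for $M\le n\le a$, start from $x(n)+Y$ and add $Z$. The corresponding piece $\cO_Z(-x(n)-Y)$ has no $H^1$, by Lemma \ref{lem:van}. Then add $E_0$. The quotient is $\cO_{\PP^1}(D(n)-4)$. By \eqref{eq:D}, its $h^1$ is $1$ if $a-n\in W_0$ and $0$ otherwise. If $n<a$, continue to $x(n+1)+Y$ by neutral steps. If $n=a$, we have reached $Z_K$, by Lemma \ref{lem:ZK}.

The total contribution is at most $4a+N$. The last step $Z_K-E_0\to Z_K$ contributes $1$, which gives the second inequality.
\end{proof}

Combining \eqref{eq:RR} with Lemmas \ref{lem:sw} and \ref{lem:tail}, we obtain
\begin{equation}\label{eq:defect}
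\sw(\cT)-p_g(X)\ \ge\ N-N'\ \ge\ 0 .
\end{equation}

\subsection{The Gorenstein property}
Suppose that $p_g(X)=\sw(\cT)$. We have $h^1(\cO_{x(M)})\le N-\chi(x(M))$. So the second inequality of Lemma \ref{lem:tail} gives
\[
h^1(\cO_{Z_K-E_0})\le\sw(\cT)-1<p_g(X)=h^1(\cO_{Z_K}).
\]
Let $\Omega$ be the canonical bundle of $\tX$. By Serre duality, $h^1(\cO_l)=h^0(\Omega(l)|_l)$ for $l>0$. The exact sequence
\[
0\to\Omega(Z_K-E_0)|_{Z_K-E_0}\to\Omega(Z_K)|_{Z_K}\to\Omega(Z_K)|_{E_0}\to0
\]
now shows that $\Omega(Z_K)|_{Z_K}$ has a section which is not zero on $E_0$. It lifts to $\tX$, since $H^1(\Omega)=0$ by Lemma \ref{lem:van}. The bundle $\Omega(Z_K)$ has degree zero on every $E_v$, and the exceptional curve is connected, so the lifted section vanishes nowhere. Hence $X$ is Gorenstein. This proves part (a).

\subsection{Functions near the Brieskorn subgraph}
Let $\mathcal R$ be the ring of rational functions on $\tX$ which are regular at all points of the curves of $\cT_1$.

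\begin{lemma}\label{lem:cusp}
Suppose that some $z\in\mathcal R$ has divisor $E_0+Z$ near these curves. Then there are $\gamma_2,\gamma_3\in\kk$ such that every $\varphi\in\mathcal R$ satisfies
\[
\varphi|_{E_0}\in\kk+\kk\,(\gamma_2t^2+\gamma_3t^3)\pmod{t^4}.
\]
\end{lemma}

\begin{proof}
Let $\varphi\in\mathcal R$ have order $k$ along $E_1$. The part of its divisor supported on $\cT_1$ is anti--nef on $\cT_1$, hence at least $y(k)$. So $\varphi$ induces a nonzero section of $\cO_{E_1}(-y(k))=\cO_{\PP^1}(d(k))$. For $k<4\rho$, by \eqref{eq:d}, the space of such sections has dimension at most one, and it is nonzero only for $k\in10\Z_{\ge0}$ or $k\in2\rho+10\Z_{\ge0}$.

The function $z$ has order $10$ along $E_1$. Among the functions in $\mathcal R$ with order in $2\rho+10\Z_{\ge0}$, let $\xi$ be one of smallest order; put $\xi=0$ if there is none. Cancelling leading terms successively, we can write
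\[
\varphi=P(z)+\xi\,Q(z)+\psi,
\]
where $P,Q$ are polynomials and $\psi$ has order at least $4\rho$ along $E_1$. By \ref{ss:T1}, $\xi$ vanishes to order at least $2$ along $E_w$, and $\psi$ to order at least $4$. As $z|_{E_0}=0$, the claim follows.
\end{proof}

\subsection{The equations}
Suppose that $p_g(X)>\sw(\cT)-g$. By \eqref{eq:defect}, fewer than $g$ elements of $W$ are not attained. Call an edge $e$ \emph{good} if $n_e$ and $n_e-1$ are both attained. Fewer than $2g$ edges are not good. In particular, good edges exist.

Let $n\in W$ be attained. The divisor of $\varphi_n$ is $x(n)+\Gamma$, where $\Gamma$ is effective and does not contain $E_0$. By \eqref{eq:x}, $\Gamma$ has intersection number zero with $E_0$ and with every curve of $\cT_1$. So $\Gamma$ is disjoint from $E_0$. Then it does not contain $E_w$, hence it is disjoint from $E_w$. Continuing along the graph, we see that $\Gamma$ is disjoint from all curves of $\cT_1$.

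For a good edge $e$, the function $z_e=\varphi_{n_e}/\varphi_{n_e-1}$ therefore satisfies the hypothesis of Lemma \ref{lem:cusp}. If $e'$ is another good edge, then $z_e/z_{e'}$ is a unit of $\mathcal R$. Near $E_0$ its divisor is $x(n_e)-x(n_e-1)-x(n_{e'})+x(n_{e'}-1)$. By Proposition \ref{prop:theta}(iii), its restriction to $E_0$ is a constant multiple of
\[
\prod_{j\in e'}(1-u_jt)\Big/\prod_{j\in e}(1-u_jt).
\]
Taking the logarithm modulo $t^4$ and applying Lemma \ref{lem:cusp}, we get
\[
\sum_{i=1}^3\Big(\sum_{j\in e}u_j^i-\sum_{j\in e'}u_j^i\Big)\frac{t^i}{i}\ \in\ \kk\,(\gamma_2t^2+\gamma_3t^3).
\]

If $\gamma_2=0$, then $\sum_{j\in e}(u_j,u_j^2)$ is the same for all good edges. If $\gamma_2\ne0$, then a translation of the coordinate $u$ makes $\gamma_3=0$, and in the new coordinate $\sum_{j\in e}(u_j,u_j^3)$ is the same for all good edges. In both cases Proposition \ref{prop:hyper}(b) gives $\varrho(X)\in V(\kk)$. This proves part (b).

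\section{The proof of Theorem \ref{th:main}(c)}\label{s:model}

\subsection{A formal surface}
Let $u_j\in\kk$ $(j\in J)$ be any distinct points. Let $C$ be the projective curve obtained by gluing $\operatorname{Spec}\kk[u]$ and $\operatorname{Spec}\kk[t^2,t^5]$ along $t=1/u$. It has arithmetic genus two. Its local ring at the cusp consists of the rational functions which are regular at $t=0$ and have no terms $t$ and $t^3$. Put
\[
\cL_n=\cO_C\Big(\sum_{j\in J}\fl{n\theta_j}\cdot(u_j)\Big).
\]
This line bundle has Euler characteristic $D(n)-1$.

We glue a formal surface along $C$ from two charts. The first is the completion of
\[
\operatorname{Spec}\ \bigoplus_{n\ge0}\ \kk[u]\cdot z^n\prod_j(u-u_j)^{-\fl{n\theta_j}}
\]
along the curve $\operatorname{Spec}\kk[u]$ defined by the part of positive degree. Away from the points $u_j$, this surface is a product with coordinates $u,z$. Near $u_j$ it is toric in the coordinates $(u-u_j,z)$, with the cone spanned by $(0,1)$ and $(1,\theta_j)$. The minimal resolution of this cone is a string of type $\alpha_j/\omega_j$, whose first curve corresponds to the ray $(1,\ce{\theta_j})$.

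The second chart is the completion of $\{\eta^2=\xi^5+z^\rho\}$ along $\{z=0\}=\operatorname{Spec}\kk[t^2,t^5]$, with the points $u_j$ removed. Away from the cusp it is a formal product with coordinates $t,z$, by means of
\[
\xi=t^2,\qquad\eta=t^5\,(1+z^\rho t^{-10})^{1/2}.
\]

Glue the charts by $t=1/u$, keeping the same $z$, and call the result $\fX'$. Let $\cI_n$ be the ideal of functions of order at least $n$ along $C$. Modulo $z^\rho$ the second chart is a product, also at the cusp. As $\rho>a$, we obtain an isomorphism of sheaves
\begin{equation}\label{eq:split}
\cO_{\fX'}/\cI_{a+1}\cong\bigoplus_{n=0}^a\cL_n\,z^n .
\end{equation}

Let $\pi:\fX\to\fX'$ be induced by the resolutions of the two charts, and let $E_0$ be the strict transform of $C$. The function $z$ has order $1$ along $E_0$ and $E_w$, and order $\ce{\theta_j}$ along the first curve of the string $j$. It has no other zeros or poles near $E_0$. Hence $E_0^2=-1-\sum\ce{\theta_j}$, and the curves of $\fX$ form the graph $\cT$.

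\subsection{Contraction}
The formal surface $\fX$ is the completion of the resolution of a singularity. This is a case of Artin's contraction theorem \cite{A70}; we recall the argument.

Choose a cycle $H>0$ with $(H,E_v)<0$ for all $v$, and put $\mathcal J=\cO_{\fX}(-H)$. This is an ideal of definition, and it is ample on $H$. So $\bigoplus_nH^0(\mathcal J^n/\mathcal J^{n+1})$ is a finitely generated algebra of dimension two. For all large $n$ the sheaf $\mathcal J^n/\mathcal J^{n+1}$ is globally generated and has no $H^1$. Hence for large $n$ its sections lift to $\mathcal J^n$ and generate it.

The ring $A=H^0(\cO_{\fX})$ is complete for the filtration $H^0(\mathcal J^n)$, and its graded ring has finite codimension in the algebra above. Lifting a homogeneous system of parameters, we see that $A$ is a local ring, finite over a power series ring in two variables. Its maximal ideal generates an ideal of definition of $\fX$. By Grothendieck's algebraization theorem \cite[5.4.5]{EGA}, $\fX$ is the completion of a projective $A$--scheme $\tX$. This scheme is connected, regular and two--dimensional, and $H^0(\cO_{\tX})=A$. So $A$ is normal, and $\tX$ is a resolution of $X=\operatorname{Spec}A$.

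Thus $X$ is a singularity over $\kk$ with graph $\cT$, and $\varrho(X)=\varrho((u_j)_{j\in I})$. This proves the existence assertion of Theorem \ref{th:main}.

\subsection{The geometric genus}
Toric singularities are rational, so $R^1\pi_*\cO_{\fX}$ is supported at the cusp, where it has length $4a$ by \eqref{eq:pg1}. Coherent sheaves on $\fX'$ have no $H^2$. The Leray sequence and \eqref{eq:split} therefore give
\begin{equation}\label{eq:low}
p_g(X)=4a+h^1(\cO_{\fX'})\ \ge\ 4a+\sum_{n=0}^a\big(h^0(\cL_n)-D(n)+1\big).
\end{equation}

Now take a point of $V(\kk)$, and choose the $u_j$ by Propositions \ref{prop:hyper}(a) and \ref{prop:theta}(iv). Then $\varrho(X)$ is the given point. We claim that $h^0(\cL_n)\ge c_n$ for $0\le n\le a$, with $c_n$ as in Lemma \ref{lem:sw}.

If $D(n)<0$, then $c_n=0$. If $D(n)\ge3$, then $c_n=D(n)-1=\chi(\cL_n)$. By \eqref{eq:D}, the remaining cases are $n\in W_0$ and $a-n\in W_0$. Proposition \ref{prop:theta}(i) gives $G(n)+G(a-n)=G(a)=0$, so $G(n)=0$ in both cases. This means that, modulo $t^4$, the logarithm of
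\[
\psi_n=\prod_{j\in J}(1-u_jt)^{-\fl{n\theta_j}}
\]
has no terms $t$ and $t^3$. Hence $\psi_n$ belongs to the local ring of the cusp. If $n\in W_0$, then $D(n)=0$, $c_n=1$, and $\psi_n$ is a section of $\cL_n$. If $a-n\in W_0$, then $D(n)=2$, $c_n=2$, and $\psi_n$ and $t^2\psi_n$ are independent sections of $\cL_n$. This proves the claim.

By \eqref{eq:low} and Lemma \ref{lem:sw} we get $p_g(X)\ge\sw(\cT)$, and by part (a) equality holds. This completes the proof of Theorem \ref{th:main}.\qed

\end{document}
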